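\documentclass[smallextended,numbook]{svjour3}
\usepackage{amsmath,amssymb}
\smartqed
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\mi{\mathrm{i}}
\def\dt{{\Delta t}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{The optimal number of auxiliary variables in transparent boundary conditions for the wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{The optimal number of auxiliary variables}
\institute{}
\maketitle

\begin{abstract}
The three-dimensional wave equation is reduced to a bounded Lipschitz domain $\Omega$ by a boundary condition with finitely many auxiliary variables. We determine how many such variables are needed for transparency up to a frequency $K$. For large $K$ and small tolerance the number obeys a Weyl law $m(\Omega)K^3$, where $12\pi^3m(\Omega)$ is the phase-space volume filled by the rays that leave $\Omega$ and re-enter it. The constant vanishes only for convex domains. On every convex domain, edges and corners included, the optimal number is of order $K^2$ up to logarithmic factors. The lower bound $m(\Omega)K^3$ applies also to nonlinear and time-dependent methods. The upper bounds are attained by passive linear systems, which are accurate uniformly in time and can be coupled stably to any interior medium. The proofs use wave packets, low-rank approximation of a bilinear form on outgoing waves, and a frequency cut-off that preserves both causality and passivity.
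\end{abstract}

\section{Introduction}

When a wave problem on $\R^3$ is solved on a bounded domain $\Omega$, the exterior is represented by a transparent boundary condition. The exact condition involves the past of the solution, and every implementation carries this past in auxiliary variables. These may be stored boundary values, the unknowns of an absorbing layer, or the states of a rational approximation. If frequencies up to $K$ are resolved, then the numbers of unknowns in the interior and on the boundary are of order $K^3$ and $K^2$. A central aim of the subject is an accurate and stable boundary treatment that stays close to the second number; see Hagstrom \cite{Hag}.

For a ball this aim was reached by Alpert, Greengard \& Hagstrom \cite{AGH}, who need only a polylogarithmic number of variables for each spherical harmonic. There are related results for other separable geometries (Lubich \& Sch\"adle \cite{LubS}, Hagstrom \& Warburton \cite{HW}). Perfectly matched layers (B\'erenger \cite{Ber}) are exponentially accurate for time-harmonic waves of high frequency (Galkowski, Lafontaine \& Spence \cite{GLS2}, Averseng, Galkowski \& Spence \cite{AGS}), whereas the classical local conditions of fixed order leave an error of order one \cite{GLS1}. We know of no result for general convex domains that combines the count of \cite{AGH} with stability and accuracy for all times.

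Non-convex domains can be treated with retarded boundary integral operators, as in Abboud, Joly, Rodr\'{\i}guez \& Terrasse \cite{AJRT}. Banjai, Lubich \& Sayas \cite{BLS} proved stability and convergence of a full discretization of this kind, motivated by structures such as scaffoldings, which are much smaller than their convex hull. The integral operators reach back over a time $\diam\Omega$, however. The stored history thus has size of order $K^3$, as does a discretization of the convex hull. Fast summation (Ergin, Shanker \& Michielssen \cite{ESM}) lowers the operation count. It leaves open whether the history can be compressed as it can for the ball.

This paper settles the question for all Lipschitz domains with connected exterior $\Omega^+=\R^3\setminus\overline\Omega$. Consider the set of re-entrant positions and directions,
\begin{equation}\label{eq:R}
\cR=\{(x,\theta)\in\Omega^+\times\mathbb S^2:\ x+t\theta\in\Omega\text{ for some }t<0\text{ and some }t>0\},
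\end{equation}
and put $m(\Omega)=|\cR|/(12\pi^3)$. Let $n(K,\varepsilon)$ be the least number of auxiliary variables of a passive boundary condition that has error at most $\varepsilon$ up to frequency $K$. We prove that
\[
m(\Omega)-C\varepsilon\ \le\ \liminf_{K\to\infty}\frac{n(K,\varepsilon)}{K^3}\ \le\ \limsup_{K\to\infty}\frac{n(K,\varepsilon)}{K^3}\ \le\ m(\Omega).
\]
The constant $m(\Omega)$ is positive unless $\Omega$ is convex. For convex $\Omega$ and small $\varepsilon$ we prove
\[
cK^2\le n(K,\varepsilon)\le C_\varepsilon K^2\log^7K .
\]
On a given boundary element space the upper bounds depend only polylogarithmically on $1/\varepsilon$. The cubic lower bound needs neither linearity nor stability of the method. Thus the auxiliary variables can be made asymptotically negligible against the interior unknowns if and only if the domain is convex. For a scaffolding with beams of thickness $w$ we find $m(\Omega)=O(w^2)$, while the corresponding coefficients for the boundary history and the convex hull are of order $w$ and $1$.

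These results count the variables that evolve in time. The matrices of the optimal systems are in general dense, and we make no claim on the cost of storing or applying them. The powers of the logarithm are not optimized.

Counting degrees of freedom by phase-space volume is a classical idea; see Landau \cite{Lan}, and Engquist \& Zhao \cite{EZ} and Gustafsson \cite{Gus} for the interaction of two bodies at a single frequency. We borrow balanced truncation (Enns \cite{Enn}, Glover \cite{Glo}) and the use of divided differences of a transfer function (cf.\ Mayo \& Antoulas \cite{MA}, Beckermann \& Townsend \cite{BT}). Complex deformation along the normals of a convex set comes from the theory of perfectly matched layers (Lassas \& Somersalo \cite{LS}). The antipodal argument for nonlinear methods is that of DeVore, Howard \& Micchelli \cite{DHM}.

Section 2 prepares the tools from systems theory. Section 3 studies the exterior impedance map of the Helmholtz equation, and Section 4 uses it to formulate the boundary conditions and their coupling to the interior. In Section 5 we prove the lower bounds by sending wave packets across the gaps of $\Omega$. A Hilbert--Schmidt estimate replaces the analysis of reflections and makes smoothness of the boundary unnecessary.

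In Section 6 we bound the numerical rank of the form $\int_{\Omega^+}uu'\,dx$, taken without complex conjugation, on outgoing waves. Section 7 turns this bound into a passive system. The obstacle there is that a causal frequency cut-off introduces a delay. We therefore apply a non-causal cut-off to the difference between the exterior and a thin layer, which is already delayed by the finite speed of propagation. Section 8 combines the bounds into the main result, Theorem~\ref{thm:main}.

\section{Preparation: Passive systems and Hankel operators}

\subsection{Passive systems}

Let $Y$ be a real Hilbert space, complexified when needed. A \emph{system of order $n$} on $Y$ maps an input $a$ to an output $b$ by
\begin{equation}\label{eq:system}
\dot z=\mathbf Az+\mathbf Ba,\qquad b=\mathbf Cz+\mathbf Da,\qquad z(t)\in\R^n,
\end{equation}
with bounded real operators, starting from rest. Its transfer function is $S_n(s)=\mathbf D+\mathbf C(s-\mathbf A)^{-1}\mathbf B$, and we write $b=S_n(\partial_t)a$. The system is \emph{passive} if
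\begin{equation}\label{eq:passive}
2z\cdot(\mathbf Az+\mathbf Ba)\le\|a\|^2-\|\mathbf Cz+\mathbf Da\|^2\qquad\text{for all }z\in\R^n,\ a\in Y .
\end{equation}
Then $\|S_n(s)\|\le1$ for $\Re s>0$. For $\dim Y<\infty$ the bounded real lemma \cite{AV} gives the converse: a transfer function of order $n$ with this bound belongs to a passive system of order at most $n$.

\subsection{Hankel operators and rational approximation}

Let $\Pi$ be multiplication by the indicator function of $t>0$ on $L_2(\R;Y)$. We identify a bounded operator function $X$ on the imaginary axis with its Fourier multiplier. The commutator $[\Pi,X]$ has norm at most $\|X\|_\infty$. If $X$ is Lipschitz continuous, then in the frequency variables the commutator has, up to a constant factor, the integral kernel
\begin{equation}\label{eq:loewner}
\frac{X(\mi\omega)-X(\mi\omega')}{\mi\omega-\mi\omega'} .
\end{equation}
If $X$ extends to a bounded analytic function on $\Re s>0$, then $[\Pi,X]=\Pi X(I-\Pi)$ is the Hankel operator, which maps past inputs to future outputs. For a system of order $n$ it has rank at most $n$.

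We use the error bound of balanced truncation \cite{Enn,Glo} in the following form. Suppose that an asymptotically stable system of order $n'$ on $\R^N$ has the Hankel singular values $\sigma_1\ge\sigma_2\ge\dots$. Then its transfer function differs from that of an asymptotically stable system of order at most $n$ by at most $2n'\sigma_{n+1}$ on $\Re s\ge0$.

\begin{lemma}\label{lem:rational}
Let $0<\eta\le1$, and let the $N\times N$ matrix function $\Phi$ be analytic for $\Re s>-\eta$, real for real $s$, and bounded for $\Re s\ge0$. Assume that $\|\Phi(s)\|\le M(1+|s|)^{-8}$ for $|\Re s|<\eta$. If $[\Pi,\Phi]$ is within $\sigma\in(0,1]$ of an operator of rank $n$, then there is a system of order at most $n$ whose transfer function satisfies
\[
\|\Phi(s)-\Phi_n(s)\|\le CN(1+M\eta^{-3})\,\sigma^{1/2},\qquad \Re s\ge0 .
\]
\end{lemma}
\begin{proof}
In the variable $\zeta=(1-s)/(1+s)$ the function $\Phi$ is bounded and analytic in the unit disc. By Cauchy's estimates in the strip, its boundary values have $C^3$ norm at most $CM\eta^{-3}$. Its Taylor polynomial of degree $J=\lceil\sigma^{-1/2}\rceil$ therefore has a uniform error of at most $CM\eta^{-3}\sigma$. This polynomial is the transfer function of an asymptotically stable system of order $NJ$, for which $\sigma_{n+1}\le\sigma+CM\eta^{-3}\sigma$. Balanced truncation gives the result.
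\qed\end{proof}

\section{Impedance map for the Helmholtz equation}

\subsection{Definition and basic identities}

Throughout, $\Omega\subset\R^3$ is a bounded open set with Lipschitz boundary $\Gamma$ and outer normal $\nu$, and $\Omega^+$ is connected. Constants $c,C>0$ depend only on $\Omega$ unless stated otherwise. We write $(u,v)=\int_{\Omega^+}uv$ and $\langle u,v\rangle=\int_\Gamma uv$. Both forms are \emph{bilinear}. Norms without a subscript are $L_2$ norms or the induced operator norms, and $\gamma$ is the trace on $\Gamma$.

For $\Re s>0$ and $a\in L_2(\Gamma)$, let $u=U(s)a\in H^1(\Omega^+)$ solve
\begin{equation}\label{eq:helm}
q_s(u,v):=(\nabla u,\nabla v)+s^2(u,v)+s\langle u,v\rangle=\langle a,v\rangle\qquad\text{for all }v\in H^1(\Omega^+).
\end{equation}
This means that $s^2u-\Delta u=0$ in $\Omega^+$ and $su-\partial_\nu u=a$ on $\Gamma$. The \emph{impedance map} is
\[
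S(s)a=s\gamma u+\partial_\nu u=2s\gamma u-a .
\]
Since
\begin{equation}\label{eq:coercive}
\Re q_s(v,\overline{sv})=\Re s\,\bigl(\|\nabla v\|^2+\|sv\|^2\bigr)+\|s\gamma v\|^2,
\end{equation}
problem \eqref{eq:helm} is uniquely solvable, $S$ is analytic, and
\begin{equation}\label{eq:contraction}
\|S(s)a\|^2=\|a\|^2-4\,\Re s\,\bigl(\|\nabla u\|^2+\|su\|^2\bigr).
\end{equation}
In particular $\|S(s)\|\le1$. The same holds if $H^1(\Omega^+)$ is replaced in \eqref{eq:helm} by any closed subspace that is invariant under conjugation.

For $u=U(s)a$ and $u'=U(s')a'$, testing each equation with the other solution gives
\begin{equation}\label{eq:recip}
\langle a',u\rangle-\langle a,u'\rangle=-(s-s')\bigl((s+s')(u,u')+\langle u,u'\rangle\bigr).
\end{equation}
Taking $s'=s$ shows that $S(s)$ is symmetric for $\langle\cdot,\cdot\rangle$. By \eqref{eq:recip}, the left-hand side of the next formula equals $\langle a,u'\rangle-s(s+s')(u,u')-s\langle u,u'\rangle$. We write $s+s'=2s-(s-s')$ and eliminate $(s-s')(u,u')$ with \eqref{eq:recip}. This yields
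\begin{equation}\label{eq:divdiff}
\begin{split}
\frac{\langle a',(S(s)-S(s'))a\rangle}{2(s-s')}={}&-2s^2(u,u')+\langle a,u'\rangle\\
&-\frac{s\langle a',u\rangle-s\langle a,u'\rangle+2s^2\langle u,u'\rangle}{s+s'} .
\end{split}
\end{equation}
The only volume integral now has a coefficient that depends on $s$ alone. This is needed for the sharp constant.

\subsection{Complex rays and continuity up to the imaginary axis}

For $X\in\C^3$ with $X\cdot X\notin(-\infty,0]$ put
\[
\rho(X)=\sqrt{X\cdot X},\qquad g_s(X)=\frac{e^{-s\rho(X)}}{4\pi\rho(X)} .
\]
Let $X=(\alpha+\tau)e+w$ with a real unit vector $e$, a real vector $w\perp e$, $\alpha>0$ and $-3\pi/8\le\arg\tau\le0$. From $\rho^2=(\alpha+\tau)^2+|w|^2$ and $2(\Re\rho)^2=|\rho^2|+\Re\rho^2$ we obtain
\begin{equation}\label{eq:ray}
\Re\rho\ge\alpha+\Re\tau,\qquad \Im\rho\le0,\qquad |\rho|\ge c|X| .
\end{equation}
If $\alpha$ and $|w|$ stay bounded, then $\rho=\tau+O(1)$. For $\Re s>0$ and $\Im s\ge0$ it follows that
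\begin{equation}\label{eq:raydecay}
\begin{aligned}
\Re(s\rho)&\ge\Re s\ \Re\tau,\\
\Re(s\rho)&\ge\tfrac12|s||\tau|\qquad\text{if }|\tau|\ge C\text{ and }|\arg\tau+\tfrac\pi4|\le\tfrac\pi{16}.
\end{aligned}
\end{equation}
An integral over $\tau>0$ of a product of such kernels and a polynomial can thus be moved to the ray $\arg\tau=-\pi/4$ by Cauchy's theorem.

\begin{lemma}\label{lem:lipschitz}
For $\Re s>0$ we have $\|I+S(s)\|\le C|s|$ and $\|S'(s)\|\le C(1+|s|)^4$.
\end{lemma}
\begin{proof}
Let $u=U(s)a$ and $u'=U(s)a'$ with $\|a\|=\|a'\|=1$. Let $B$ be a ball containing all points within distance $2$ of $\Omega$, and let $D=B\cap\Omega^+$, which is connected.

(a) We show that $\|\gamma u\|\le C$, which is the first assertion. Since $\|s\gamma u\|\le1$, we may assume that $|s|$ is small. Cutting off $u$ near $\Gamma$ shows that $u=g_s*f$ outside the $1$-neighbourhood of $\Omega$, with $f$ supported in this neighbourhood and $\|f\|_{L_1}\le C\|u\|_{H^1(D)}$. On $\partial B$ the function $u$ and its gradient differ from those of $u_0=g_0*f$ by at most $C|s|\,\|u\|_{H^1(D)}$. The decaying harmonic function $u_0$ satisfies $-\int_{\partial B}\bar u_0\,\partial_ru_0\ge c\int_{\partial B}|u_0|^2$. Green's formula on $D$ now gives
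\[
\|\nabla u\|_{L_2(D)}^2+c\|u\|_{L_2(\partial B)}^2\le C|s|\,\|u\|_{H^1(D)}^2+\|\gamma u\| .
\]
The left-hand side controls $\|u\|_{H^1(D)}^2$, and the claim follows.

(b) By conjugation we may take $\Im s\ge0$. Green's representation formula writes $u$ as a sum of layer potentials whose densities $\gamma u$ and $\partial_\nu u$ are bounded in $L_2(\Gamma)$. On $D\times\Gamma$ their kernels are bounded by $C(1+|s|)|x-y|^{-2}$. The Cauchy--Schwarz inequality with the splitting $2=\frac34+\frac54$ of the exponent gives $\|u\|_{L_2(D)}\le C(1+|s|)$.

Outside $B$ we use polar coordinates and rotate the radial integral of $uu'$. On the rotated ray, \eqref{eq:ray} and \eqref{eq:raydecay} bound $u$ and $u'$ by $C(1+|s|)/(1+|\tau|)$, with an additional factor $e^{-|s||\tau|/2}$ for $|\tau|\ge C$. Hence $|(u,u')|\le C(1+|s|)^2(1+|s|^{-1})$. We conclude with \eqref{eq:divdiff} for $s'\to s$.
\qed\end{proof}

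\section{Transparent boundary conditions with auxiliary variables}

\subsection{The exact condition and its approximations}

Let $u$ solve the wave equation in $\Omega^+$, starting from rest, and put
\begin{equation}\label{eq:ab}
a=\dot u-\partial_\nu u,\qquad b=\dot u+\partial_\nu u\qquad\text{on }\Gamma .
\end{equation}
Then $b=S(\partial_t)a$. Imposed on the traces of the interior solution, this relation is the exact transparent boundary condition. The exterior energy $E^+=\frac12\int_{\Omega^+}(|\dot u|^2+|\nabla u|^2)$ satisfies
\begin{equation}\label{eq:energy}
4\dot E^+=\|a\|^2-\|b\|^2 ,
\end{equation}
so that $L_2(\Gamma)$ is the natural space for $a$ and $b$.

Let $Y$ be a closed real subspace of $L_2(\Gamma)$, for example a boundary element space, with orthogonal projection $P_Y$. Put $S_Y=P_YS|_Y$. We define $n_Y(K,\varepsilon)$ as the least order of a passive system on $Y$ such that
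\begin{equation}\label{eq:accuracy}
\|S_n(s)-S_Y(s)\|\le\varepsilon\qquad\text{for }\Re s>0,\ |s|\le K .
\end{equation}
For $Y=L_2(\Gamma)$ we write $n(K,\varepsilon)$. As $\Re s$ may be arbitrarily small, no final time enters this definition. The systems that we construct also satisfy
\begin{equation}\label{eq:strict}
\|S_n(s)\|\le1-\varepsilon/4\qquad\text{for }\Re s>0 .
\end{equation}

\subsection{Coupling to the interior}

Consider $\mu\ddot u-\nabla\cdot(\kappa\nabla u)=f$ in $\Omega$ with zero initial values, where $\mu$ and $\kappa$ are measurable and bounded above and below by positive constants. In \eqref{eq:ab} we then use the conormal derivative. Let $E[u]=\frac12\int_\Omega(\mu|\dot u|^2+\kappa|\nabla u|^2)$. Under \eqref{eq:strict} the condition $b=S_n(\partial_t)a$ reads
\[
\partial_\nu u=-\bigl((I-S_n)(I+S_n)^{-1}\bigr)(\partial_t)\,\dot u .
\]
The operator $(I-S_n)(I+S_n)^{-1}$ is bounded and has non-negative real part. The Lax--Milgram lemma in the Laplace domain therefore gives a unique solution $u_n$. Let $u$ be the solution with the exact condition.

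\begin{lemma}\label{lem:coupling}
For a passive system on $Y=L_2(\Gamma)$ with \eqref{eq:accuracy} and \eqref{eq:strict},
\[
\frac d{dt}\Bigl(E[u_n]+\tfrac14|z|^2\Bigr)\le\int_\Omega f\dot u_n .
\]
If $a\in L_2(\R_+\times\Gamma)$ agrees with $\dot u-\partial_\nu u$ up to time $t$, and $a_{>K}$ is its part with temporal frequencies $|\omega|>K$, then
\[
E[u_n-u](t)\le\varepsilon\,\|a\|^2+4\varepsilon^{-1}\|a_{>K}\|^2 .
\]
\end{lemma}
\begin{proof}
The energy flux into $\Omega$ is $\frac14(\|b\|^2-\|a\|^2)$, so \eqref{eq:passive} gives the first estimate. The traces of $e=u_n-u$ satisfy $b_e=S_n(\partial_t)a_e+d$ with $d=(S_n-S)(\partial_t)a$. In the norm of $L_2((0,t)\times\Gamma)$, causality and \eqref{eq:strict} give
\[
4E[e](t)=\|b_e\|^2-\|a_e\|^2\le\bigl((1-\tfrac\varepsilon4)\|a_e\|+\|d\|\bigr)^2-\|a_e\|^2\le4\varepsilon^{-1}\|d\|^2 .
\]
By Plancherel's formula, $\|d\|^2\le\varepsilon^2\|a\|^2+4\|a_{>K}\|^2$.
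\qed\end{proof}

\subsection{Re-entrant rays}

The set $\cR$ of \eqref{eq:R} is open. Its measure is taken with respect to $dx\,d\theta$, where $|\mathbb S^2|=4\pi$. Let $\cR_r$ be the set of $(x,\theta)\in\Omega^+\times\mathbb S^2$ for which both half-lines $x\pm\R_+\theta$ come within distance $r$ of $\Omega$.

\begin{lemma}\label{lem:geometry}
We have $m(\Omega)=0$ if and only if $\Omega$ is convex. Moreover $|\cR_r|\to|\cR|$ as $r\to0$, and
\begin{equation}\label{eq:m}
m(\Omega)=\frac1{12\pi^3}\iint\frac{|\nu_y\cdot(y-y')|\,|\nu_{y'}\cdot(y-y')|}{|y-y'|^3}\,d\Gamma_y\,d\Gamma_{y'},
\end{equation}
where the integral is over the pairs for which the open segment from $y$ to $y'$ lies in $\Omega^+$.
\end{lemma}
\begin{proof}
For convex $\Omega$ the set $\cR$ is empty. Otherwise some segment with end points in $\Omega$ leaves $\Omega$, and after a small translation it meets $\Omega^+$. Then $\cR$ is non-empty and open.

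Fix $\theta$, and consider the points of $\Gamma$ where there is no tangent plane or where $\nu\cdot\theta=0$. By the area formula, their projection along $\theta$ has measure zero. Almost every line of direction $\theta$ thus crosses between $\Omega$ and $\Omega^+$ wherever it meets $\Gamma$. Hence $\bigcap_{r>0}\cR_r$ differs from $\cR$ by a null set, which proves the convergence.

Finally write $x=y+t\theta$, where $y$ is the last point of $\Gamma$ before $x$ and $y'$ is the next one. Then $dx=|\nu_y\cdot\theta|\,d\Gamma_y\,dt$ and $d\theta=|\nu_{y'}\cdot\theta|\,|y-y'|^{-2}d\Gamma_{y'}$. Integration over $0<t<|y-y'|$ gives \eqref{eq:m}.
\qed\end{proof}

For example, let $\Omega$ be a union of straight convex beams of thickness $w$ around finitely many fixed segments, any two of which share at most one point. Only pairs on different beams contribute to \eqref{eq:m}, and the integrand is at most $|y-y'|^{-1}$. Hence $m(\Omega)=O(w^2)$, which is the order of the volume of $\Omega$.

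\section{Lower bounds}

\subsection{Setting of the lower bound}

Put $T=\diam\Omega$. We call a family of spaces $Y=Y_K$ \emph{resolving} if, as $K\to\infty$,
\begin{equation}\label{eq:resolving}
\sup_{|\xi|\le K}\|(I-P_Y)(w\,e^{\mi x\cdot\xi})\|_{L_2(\Gamma)}\to0\qquad\text{for }w=1,\nu_1,\nu_2,\nu_3 .
\end{equation}
Examples are $L_2(\Gamma)$ itself and the piecewise constants on meshes of width $o(1/K)$.

Let $\mathcal A_K$ be the set of real inputs $a\in L_2(\R;Y)$ that are supported in $[-T,0]$ and satisfy $\|a\|\le1$ and $\|a_{>K}\|\le1/K$. A \emph{method with memory $n$ and error $\varepsilon$} consists of a continuous map $Z:\mathcal A_K\to\R^n$ and an arbitrary map $\Psi$ such that
\begin{equation}\label{eq:method}
\|\Psi(Z(a))-S_Y(\partial_t)a\|_{L_2((0,T)\times\Gamma)}\le\varepsilon\qquad\text{for all }a\in\mathcal A_K .
\end{equation}
The vector $Z(a)$ is whatever the method has retained at time $0$. A passive system with \eqref{eq:accuracy} is such a method, with $Z(a)=z(0)$ and error $\varepsilon+2/K$.

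\subsection{Wave packets in the gaps}

\begin{lemma}\label{lem:packets}
There is an absolute constant $C_0$ with the following property. Let $Y$ be resolving and $\varepsilon,\vartheta>0$. For large $K$ there is a real linear space of inputs, of dimension at least $(m(\Omega)-C_0|\Gamma|T\varepsilon-\vartheta)K^3$, whose unit ball lies in $\mathcal A_K$ and on which
\[
\|S_Y(\partial_t)a\|_{L_2((0,T)\times\Gamma)}\ge2\varepsilon\|a\| .
\]
\end{lemma}
\begin{proof}
(a) The open set of all $(x,\xi)$ with $0<|\xi|<1$ and $(x,\xi/|\xi|)\in\cR$ has volume $|\cR|/3$. We exhaust it, up to an arbitrarily small volume, by finitely many disjoint products $Q_j\times\Theta_j$ of open cubes that are compactly contained in it. We take them so small that there are times $-T<t_j^-<0<t_j^+<T$ with
\[
x+t_j^\pm\,\xi/|\xi|\in\Omega\qquad\text{for all }x\in\overline Q_j,\ \xi\in\overline\Theta_j .
\]
Let $d_j$ be slightly smaller than the side of $Q_j$. Choose a real $\psi_j\in C_c^\infty(Q_j)$ with $\sum_{k\in\mathbb Z^3}\psi_j(x+kd_j)^2=d_j^{-3}$. The functions $\psi_je^{\mi x\cdot\xi}$ with $\xi\in(2\pi/d_j)\mathbb Z^3$ are then orthonormal. Choose $\beta_j\in C_c^\infty(\Theta_j)$ equal to $1$ near a slightly smaller closed cube $\Theta_j'$. For each pair $\alpha=(j,\xi)$ with a lattice point $\xi\in K\Theta_j'$ define, with $D=-\mi\nabla$,
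\[
e_\alpha=\beta_j(D/K)\bigl(\psi_je^{\mi x\cdot\xi}\bigr),\qquad u_\alpha(t)=|D|^{-1}e^{-\mi t|D|}e_\alpha .
\]
Since $2(2\pi)^{-3}|\cR|/3=m(\Omega)$, we can arrange that the number $M$ of these pairs satisfies $2M\ge(m(\Omega)-\vartheta/2)K^3$ for large $K$.

We have $e_\alpha=\psi_je^{\mi x\cdot\xi}+O(K^{-\infty})$. Two different products $Q_j\times\Theta_j$ are disjoint in at least one factor, so the Gram matrix of the $e_\alpha$ is $I+O(K^{-\infty})$. Each $u_\alpha$ solves the wave equation on $\R^3$. Integration by parts in the Fourier integral shows that for $|t|\le T$ it is $O(K^{-\infty})$, in every Sobolev norm and with its time derivatives, at any fixed distance from $\{x+t\xi/|\xi|:x\in\overline Q_j,\ \xi\in\overline\Theta_j\}$. In particular it is $O(K^{-\infty})$ on $\overline{\Omega^+}$ for $t$ near $t_j^\pm$, and on $\overline\Omega$ for $t$ near $0$.

(b) Let $\chi_j\in C_c^\infty(t_j^-,0)$ take values in $[0,1]$ and equal $1$ outside these neighbourhoods of $t_j^-$ and $0$. On $\R\times\Gamma$ put
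\[
a_\alpha=\chi_j\,(\partial_t-\partial_\nu)u_\alpha,\qquad b_\alpha=1_{(0,t_j^+)}\,(\partial_t+\partial_\nu)u_\alpha .
\]
For $c\in\C^M\cong\R^{2M}$ let $u_c=\Re\sum c_\alpha u_\alpha$, and define $a_c$ and $b_c$ in the same way. Waves of positive and negative frequency are orthogonal in energy, so $u_c$ has energy $(\frac12+o(1))|c|^2$.

Let $v$ be the exterior solution with input $a_c$. Apply \eqref{eq:energy} on $(t_j^-,0)$ to the difference between $u_\alpha$ and the exterior solution with input $a_\alpha$. It follows that $v$ and $u_c$ differ at $t=0$ by $O(K^{-\infty})|c|$ in the exterior energy norm. Next apply the polarized form of \eqref{eq:energy} to $v$ and $u_\alpha$ on $(0,t_j^+)$. The input of $v$ vanishes there, and $u_\alpha$ has left $\Omega^+$ at time $t_j^+$. Summation over $\alpha$ gives
\begin{equation}\label{eq:pairing}
\int_0^T\langle S(\partial_t)a_c,b_c\rangle\,dt=2\bigl((\dot v,\dot u_c)+(\nabla v,\nabla u_c)\bigr)\big|_{t=0}+o(1)|c|^2=(2+o(1))|c|^2 .
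\end{equation}

(c) For fixed $t$ consider the operators $e\mapsto(\partial_t\mp\partial_\nu)|D|^{-1}e^{-\mi t|D|}e|_\Gamma$ on functions with spectrum in $|\xi|\le K$. Their squared Hilbert--Schmidt norms are
\[
(2\pi)^{-3}\int_{|\xi|\le K}\bigl\|(1\pm\nu\cdot\xi/|\xi|)\,e^{\mi x\cdot\xi}\bigr\|_{L_2(\Gamma)}^2\,d\xi\le|\Gamma|K^3 .
\]
As the $e_\alpha$ are almost orthonormal, the quadratic form $\|a_c\|^2+\|b_c\|^2$ on $\R^{2M}$ has trace at most $C_0|\Gamma|TK^3$. Hence at most $C_0|\Gamma|T\varepsilon K^3$ of its eigenvalues exceed $1/\varepsilon$. By the same computation and \eqref{eq:resolving}, the form $\|(I-P_Y)a_c\|^2+\|(I-P_Y)b_c\|^2$ has trace $o(K^3)$. It is therefore $o(1)|c|^2$ on a subspace of codimension $o(K^3)$.

Using \eqref{eq:pairing} and $\|S\|\le1$, we obtain a subspace of $\R^{2M}$ of the stated dimension on which
\[
\|a_c\|^2+\|b_c\|^2\le\varepsilon^{-1}|c|^2,\qquad\int_0^T\langle S_Y(\partial_t)P_Ya_c,b_c\rangle\,dt\ge|c|^2 .
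\]
On this subspace
\[
\|S_Y(\partial_t)P_Ya_c\|_{L_2((0,T)\times\Gamma)}\ge|c|^2/\|b_c\|\ge2\varepsilon\|a_c\|\ge2\varepsilon\|P_Ya_c\|,
\]
and also $\|P_Ya_c\|\ge|c|^2/\|b_c\|\ge\varepsilon^{1/2}|c|$. The inputs $P_Ya_c$ thus form a space of the same dimension. The temporal spectrum of $u_\alpha$ lies in $K$ times a fixed compact subset of $(-1,1)$, and $\chi_j$ is smooth. So $\|(P_Ya_c)_{>K}\|=O(K^{-\infty})|c|$, and the unit ball of this space lies in $\mathcal A_K$.
\qed\end{proof}

\subsection{Volume and area bounds}

\begin{theorem}\label{thm:lower}
Let $Y$ be resolving and $\varepsilon>0$. Every method with memory $n$ and error $\varepsilon$ satisfies
\[
n\ge\bigl(m(\Omega)-C_0|\Gamma|T\varepsilon-o(1)\bigr)K^3\qquad\text{as }K\to\infty .
\]
The same holds if $Z$ is an arbitrary map into $\{0,1\}^n$.
\end{theorem}
\begin{proof}
Let $n_0$ be the dimension of the space of Lemma~\ref{lem:packets}. If $n<n_0$, then the Borsuk--Ulam theorem gives an input $a$ on its unit sphere with $Z(a)=Z(-a)$. By \eqref{eq:method} the exact output of $a$ has norm at most $\varepsilon$ on $(0,T)$, which contradicts the lemma.

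For the second statement, the exact outputs fill at least an $n_0$-dimensional ball of radius $2\varepsilon$. It takes at least $2^{n_0}$ balls of radius $\varepsilon$ to cover it.
\qed\end{proof}

\begin{lemma}\label{lem:area}
There are $c,\varepsilon_0>0$ such that $n(K,\varepsilon)\ge cK^2$ for $\varepsilon\le\varepsilon_0$ and large $K$.
\end{lemma}
\begin{proof}
The operator $S_n(K)-S_n(s)$ has rank at most $n$. Letting $s\to0$ and using Lemma~\ref{lem:lipschitz}, we see that the $(n+1)$st singular value of $I+S(K)$ is at most $2\varepsilon$.

Take $cK^2$ bump functions of width $1/K$, centred on $\Gamma$ and with disjoint supports. Every real $v$ in their span satisfies $q_K(v,v)\le CK\|\gamma v\|^2$. For $a=\gamma v$ and $u=U(K)a$, the Cauchy--Schwarz inequality for $q_K$ gives
\[
\langle a,(I+S(K))a\rangle=2Kq_K(u,u)\ge2K\frac{\langle a,v\rangle^2}{q_K(v,v)}\ge\frac2C\|a\|^2 .
\]
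This proves the result for $\varepsilon_0<1/C$.
\qed\end{proof}

\section{Low-rank structure of outgoing waves}

\subsection{Setting of the rank analysis}\label{sec:setting}

Let $\dim Y=N<\infty$ and $0<\varepsilon<1$. Fix a small $\vartheta>0$ and a constant $C_*\ge5$, to be chosen later. Put
\[
\Lambda=K(N+1)/\varepsilon,\quad \eta=\Lambda^{-5},\quad L=\lceil C_*\log\Lambda\rceil,\quad\delta=e^{-L},\quad h=1/K .
\]
We assume that $\log\Lambda\le K^{1/2}$ and that $K$ is large in terms of $\Omega$, $\vartheta$ and $C_*$. Constants in $O(\cdot)$ may depend on these three quantities.

A quantity is \emph{moderate} if it is $O(\Lambda^q)$, and \emph{negligible} if it is $O(\Lambda^q\delta)$, with an exponent $q$ that does not depend on $C_*$. An operator has \emph{numerical rank} $r$ if it is at negligible distance from an operator of rank at most $r$. A function of two groups of variables has numerical rank $r$ if, up to a uniformly negligible error, it is a sum of at most $r$ products of functions of the separate groups. For forms in $(s,a)$ and $(s',a')$ we take $\|a\|,\|a'\|\le1$, and the factors are linear in $a$ and $a'$.

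Let $\Sigma=\{s:\Re s\ge\eta,\ |s|\le3K\}$ and $\Omega_r=\{x:\dist(x,\Omega)\le r\}$. For $s\in\Sigma$ and $\|a\|\le1$, the $H^1$ norm of $u=U(s)a$ is moderate by \eqref{eq:contraction}. Multiplying $u$ by a smooth function that vanishes on $\Omega_h$ and equals $1$ outside $\Omega_{2h}$, we obtain
\begin{equation}\label{eq:potential}
u(x)=\int_{\Omega_{2h}}g_s(x-y)f(y)\,dy\qquad\text{for }x\notin\Omega_{2h},
\end{equation}
where $f$ is linear in $a$ and has moderate $L_1$ norm.

We also use the following fact. Let $Q$ be a cube of side $d\le c\dist(y,Q)$. For $s\in\Sigma$ the function $g_s(\cdot-y)$ is analytic and bounded by $Ce^{CKd}/d$ on the polydisc of radius $2d$ about the centre of $Q$. Its Taylor polynomial of degree $C(Kd+L)$ approximates it on $Q$ with error $C\delta/d$, and its gradient with error $C\delta/d^2$. This polynomial has at most
\begin{equation}\label{eq:taylor}
C(K^3d^3+L^3)
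\end{equation}
coefficients.

\subsection{Near field}

For small $\ell\ge h$ let $V_\ell$ be the space of functions in $H^1(\Omega^+)$ that vanish outside $\Omega_\ell$. We give it the norm $\|v\|_K^2=\|\nabla v\|^2+K^2\|v\|^2$, and note that $K\|\gamma v\|^2\le C\|v\|_K^2$.

\begin{lemma}\label{lem:layer}
There are operators $R(s):V_\ell'\to V_\ell$ of norm at most $C$ such that the following holds for $|s|\le3K$, with approximating subspaces of $V_\ell$ that do not depend on $s$.
\begin{enumerate}
\item If $\phi$ ranges over an $r$-dimensional subspace of $V_\ell'$, then $R(s)\phi$ is within $C\delta\|\phi\|_{V_\ell'}$ of a space of dimension $CrL$.
\item If $u\in V_\ell$ and $\phi=q_s(u,\cdot)$, then $u-R(s)\phi$ is within $C\delta\|u\|_K$ of a fixed space of dimension $CK^3\ell L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Using Lipschitz charts, cover $\Omega_\ell\cap\Omega^+$ by $CK^3\ell$ cells in $\Omega^+$ that have bounded overlap and are uniformly bi-Lipschitz images of cubes of side $c/K$. Let $V^0$ consist of the functions in $V_\ell$ with mean zero on every cell. If $c$ is small, the Poincar\'e and trace inequalities on the cells give $\Re q_s(v,\bar v)\ge\frac12\|v\|_K^2$ for $v\in V^0$ and all complex $s$ with $|s|\le7K$.

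Let $R(s)$ be the solution operator of $q_s$ on $V^0$. It is analytic and bounded in this disc. Truncating its Taylor series after $CL$ terms proves the first statement.

For the second, let $u_0$ be the component of $u$ orthogonal to $V^0$. It lies in a space of dimension $CK^3\ell$, and $u-R(s)\phi=u_0-R(s)q_s(u_0,\cdot)$. We truncate the Taylor series of the right-hand side in the same way.
\qed\end{proof}

\begin{lemma}\label{lem:near}
Take $\ell=4h$ in Lemma~\ref{lem:layer}, and identify $a$ with the functional $\langle a,\cdot\rangle$. There is a space $W_0\subset V_{4h}$ of dimension $O(K^2L^4)$ such that, for $s\in\Sigma$ and $\|a\|\le1$, the function $U(s)a-R(s)a$ is at negligible distance from $W_0$ in the $H^1$ norm over $\Omega_{3h}\cap\Omega^+$.

For $u=U(s)a$ and $u'=U(s')a'$ with $a,a'\in Y$ and $s,s'\in\Sigma$, the forms $\langle u,u'\rangle$ and $\int_{\Omega_{3h}\cap\Omega^+}uu'$ have numerical rank $O(K^2L^4+NL)$.
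\end{lemma}
\begin{proof}
Let $\chi$ be a smooth cut-off function equal to $1$ on $\Omega_{3h}$ and supported in $\Omega_{4h}$. Then
\[
q_s(\chi u,v)=\langle a,v\rangle-(2\nabla\chi\cdot\nabla u+u\Delta\chi,\,v).
\]
The support of $\nabla\chi$ is covered by $CK^2$ cubes of side $ch$. By \eqref{eq:potential} and \eqref{eq:taylor}, the last functional is at negligible distance from a fixed space of dimension $O(K^2L^3)$. The two parts of Lemma~\ref{lem:layer} now give $W_0$. For $a\in Y$, the first part approximates $R(s)a$ with $O(NL)$ further dimensions. Projecting $\chi u$ and $\chi u'$ onto the sum of these spaces gives the ranks.
\qed\end{proof}

\subsection{Far field of a convex set}

In this and the next subsection $s=\eta+\mi\omega$ and $s'=\eta+\mi\omega'$ with $0\le\omega,\omega'\le(1+\vartheta)K$. For a set $G\subset\R^3$ let
\[
I_G(s,y;s',y')=\int_Gg_s(x-y)\,g_{s'}(x-y')\,dx .
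\]

\begin{lemma}\label{lem:convex}
Let $B$ be a fixed compact convex set with non-empty interior, and let $G=\{x:\dist(x,B)>3h\}$. For $y,y'$ within distance $2h$ of $B$, the function $I_G$ has numerical rank $O(K^2L^5)$.
\end{lemma}
\begin{proof}
(a) For $\sigma$ on the parallel surface $\Gamma_1=\{\dist(\cdot,B)=1\}$, let $p(\sigma)$ be the nearest point of $B$ and $e(\sigma)=\sigma-p(\sigma)$. Both maps are Lipschitz continuous. The formula
\[
x=p(\sigma)+(3h+\tau)e(\sigma),\qquad\sigma\in\Gamma_1,\ \tau>0,
\]
parametrizes $G$. Its Jacobian is $\prod_{i=1}^2(1+(3h+\tau-1)k_i)$, where $k_i\in[0,1]$ are the principal curvatures of $\Gamma_1$, which exist almost everywhere.

By convexity, $(p-y)\cdot e\ge-2h$. Hence $x-y=(\alpha+\tau)e+w$ with $h\le\alpha\le C$, $w\perp e$ and $|w|\le C$, and likewise for $y'$. By \eqref{eq:ray} and \eqref{eq:raydecay} we may move the integral to $\tau=te^{-\mi\pi/4}$, $t>0$. The part with $t>L/\eta$ is negligible.

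(b) Split $\Gamma_1$ into $O(K^2)$ patches of diameter at most $c_1h$, where $c_1$ is a small constant. Split the range of $t$ into $[0,c_1h]$ and $O(L)$ intervals $[t_0,(1+c_1)t_0]$. Consider the product of a patch containing $\sigma_0$ and an interval of the second kind. There
\[
x=x_0(\tau)+\zeta,\qquad x_0(\tau)=p(\sigma_0)+(3h+\tau)e(\sigma_0),
\]
with $|\tau-t_0e^{-\mi\pi/4}|\le c_1t_0$ and $|\zeta|\le Cc_1h(1+t_0)$.

We regard $g_s(x_0(\tau)+\zeta-y)$ as a function of the four independent complex variables $(\tau,\zeta)$, on the polydisc with twice these radii. Put $\rho_0=\rho(x_0(\tau)-y)$. By \eqref{eq:ray} we have $|\rho_0|\ge c(h+t_0)$ and $|\rho_0|\ge c|x_0(\tau)-y|$. For small $c_1$ the square root $\rho=\rho(x_0(\tau)+\zeta-y)$ is therefore analytic on the polydisc, with
\[
|\rho-\rho_0|\le Cc_1h(1+t_0)\le\tfrac12|\rho_0| .
\]
For bounded $t_0$, the first inequality of \eqref{eq:raydecay} and $|s|h\le3$ give $\Re(s\rho)\ge-C$. For large $t_0$, the second inequality gives $\Re(s\rho)\ge0$. The function is thus bounded by $C/h$ on the polydisc. Its Taylor polynomial of degree $CL$ has negligible error on the cell and has $O(L^4)$ terms.

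On $[0,c_1h]$ the same argument applies with $x_0(0)$ in place of $x_0(\tau)$ and $|\zeta|\le Cc_1h$. Inserting these polynomials for the first factor in the rotated integral separates $(s,y)$ from $(s',y')$ with $O(K^2\cdot L\cdot L^4)$ terms. The error is negligible, since the second factor, the Jacobian and the range of integration are moderate.
\qed\end{proof}

\subsection{Far field of a general domain}

\begin{lemma}\label{lem:general}
Let $G=\R^3\setminus\Omega_{3h}$ and $y,y'\in\Omega_{2h}$. Then $I_G$ has numerical rank $\frac12m_\vartheta K^3+O(K^2L^5)$, where $m_\vartheta$ depends only on $\Omega$ and $\vartheta$, and $m_\vartheta\to m(\Omega)$ as $\vartheta\to0$. For convex $\Omega$ one can take $m_\vartheta=0$.
\end{lemma}
\begin{proof}
The convex case is Lemma~\ref{lem:convex} with $B=\overline\Omega$. In general we apply that lemma to a closed ball $B\supset\Omega_1$. It remains to integrate over the points of $G$ within distance $3h$ of $B$.

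(a) Let $Q_j$ be those cubes of a grid of width $d=\vartheta^2$ that lie in $B$ and have distance at least $\vartheta$ from $\Omega$. Choose $\psi_j\in C_c^\infty(Q_j)$ with values in $[0,1]$, equal to $1$ on the concentric cube of side $(1-\vartheta)d$, and with derivatives of order $k\le L$ bounded by $(CL/\vartheta^3)^k$. Such functions are obtained by convolving an indicator function $L$ times with a mollifier of width $c\vartheta^3/L$.

We first treat the integral with the weight $1-\sum_j\psi_j^2$. The part of its domain in $\Omega_{2\vartheta}$ is covered by Whitney cubes for the distance to $\Omega_{2h}$. There are at most $Cr^{-2}$ of these for each dyadic side $r$ between $ch$ and $C\vartheta$. The remaining part where the weight is non-zero is covered by cubes of side $\vartheta^3$. Altogether there are $O(K^2)$ cubes, of total volume at most $C\vartheta$. By \eqref{eq:taylor} this integral has numerical rank $C\vartheta K^3+O(K^2L^3)$.

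(b) Let $x_j$ be the centre of $Q_j$ and $\theta=(x_j-y)/|x_j-y|$. For $x\in Q_j$ and real vectors $w$ with $|w|\le d$,
\[
\bigl|\rho(x+\mi w-y)-|x-y|-\mi\theta\cdot w\bigr|\le C\vartheta|w| .
\]
The function $e^{\mi\omega\theta\cdot x}g_s(x-y)$ is therefore $O(e^{C\vartheta K|w|})$ at $x+\mi w$. Cauchy's estimate with radius $k/(\vartheta K)\le d$ shows that its directional derivatives of order $k\le L$ are $O((C\vartheta K)^k)$ on $Q_j$. Since $L=O(K^{1/2})$, the same holds after multiplication by $\psi_j$.

Let $c_\xi$, $\xi\in(2\pi/d)\mathbb Z^3$, be the Fourier coefficients of $\psi_jg_s(\cdot-y)$ on $Q_j$. Integrating by parts $L$ times gives
\[
c_\xi=O\Bigl(\bigl(C\vartheta K/|\xi+\omega\theta|\bigr)^L\Bigr).
\]
Let $\Xi_j$ be the set of $\xi$ with $|\xi+\omega\theta|\le3C\vartheta K$ for some admissible $\omega$ and $y$. The coefficients outside $\Xi_j$ have a negligible absolute sum. With the corresponding coefficients $c_\xi'$ for $(s',y')$,
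\[
\int\psi_j^2\,g_s(x-y)\,g_{s'}(x-y')\,dx=d^3\sum_\xi c_\xi\,c'_{-\xi} .
\]
The numerical rank of this integral is thus bounded by the number of lattice points in $\Xi_j\cap(-\Xi_j)$.

(c) Let $\xi$ lie in the lattice cell of such a point. Then $|\xi|\le(1+C\vartheta)K$. If $|\xi|\ge\vartheta^{1/2}K$, then each of $\pm\xi/|\xi|$ is within $C\vartheta^{1/2}$ of a direction that points from $x_j$ to $\Omega_{2h}$. So $(x,\xi/|\xi|)\in\cR_{C\vartheta^{1/2}}$ for every $x\in Q_j$. The total number of lattice points, summed over $j$, is at most
\[
(2\pi)^{-3}\bigl(\tfrac13|\cR_{C\vartheta^{1/2}}|+C\vartheta\bigr)K^3 .
\]
Lemma~\ref{lem:geometry} completes the proof.
\qed\end{proof}

\subsection{Divided differences of the impedance map}

\begin{lemma}\label{lem:rank}
Let $s=\eta+\mi\omega$ and $s'=\eta+\mi\omega'$. The integral operator with kernel $(S_Y(s)-S_Y(s'))/(s-s')$ on $|\omega|,|\omega'|\le(1+\vartheta)K$ has numerical rank
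\[
m_\vartheta K^3+O(K^2L^6+NL^3).
\]
\end{lemma}
\begin{proof}
For $|\arg\zeta|\le\pi/4$ and $\delta^2\le|\zeta|\le\delta^{-1}$, the function $1/\zeta$ is approximated with relative error $O(\delta)$ by a sum of $O(L^2)$ exponentials. To see this, apply the trapezoidal rule with step $c/L$ to $1/\zeta=\int_\R\exp(x-\zeta e^x)\,dx$, whose integrand is analytic and decays in $|\Im x|\le\pi/8$, and keep the nodes with $|x|\le CL$. If $\zeta$ is a sum of two variables, each exponential separates them.

We split the operator into four blocks by the signs of $\omega$ and $\omega'$. The kernel is bounded by $C/\eta$, so the strips $|\omega|<\delta^2$ and $|\omega'|<\delta^2$ are negligible in the Hilbert--Schmidt norm. For opposite signs we use the exponential sum for $1/(|\omega|+|\omega'|)$. These two blocks have numerical rank $O(NL^2)$.

For $\omega,\omega'\ge0$ we use \eqref{eq:divdiff}. By \eqref{eq:potential} and Lemmas~\ref{lem:near} and \ref{lem:general}, the term $s^2(u,u')$ has numerical rank $\frac12m_\vartheta K^3+O(K^2L^5+NL)$. The forms $\langle a,u'\rangle$ and $\langle a',u\rangle$ have rank at most $N$, and $\langle u,u'\rangle$ has numerical rank $O(K^2L^4+NL)$. The factor $1/(s+s')$ multiplies these three ranks by $O(L^2)$, as we see by taking $\zeta=e^{-\mi\pi/4}(s+s')$. The block with $\omega,\omega'\le0$ is the complex conjugate of this one.
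\qed\end{proof}

\section{Construction of passive boundary conditions}

\subsection{A thin layer and a frequency cut-off}

We keep the setting of Section~\ref{sec:setting} and put $\ell=16L/(\vartheta K)$. Let $S^\ell$ be the impedance map obtained by replacing $H^1(\Omega^+)$ with $V_\ell$ in \eqref{eq:helm}.

\begin{lemma}\label{lem:thin}
For $\Re s>0$ we have $\|S(s)-S^\ell(s)\|\le2e^{-\ell\,\Re s}$. There is a system on $Y$ of order $O(K^2L^2+NL)$ whose transfer function $H$ is a contraction for $\Re s>0$ and differs negligibly from $S_Y^\ell$ on $\Sigma$.
\end{lemma}
\begin{proof}
For an input that vanishes at negative times, the exterior wave at time $t$ is supported in $\Omega_t$. Up to $t=\ell$ it lies in $V_\ell$ and hence solves the layer problem. The operator $(S-S^\ell)(\partial_t)$, advanced by the time $\ell$, is thus causal and has norm at most $2$. This is the first bound.

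By Lemma~\ref{lem:layer}, the layer solutions for $s\in\Sigma$ and $a\in Y$ with $\|a\|\le1$ are at negligible distance from a space $W\subset V_\ell$ of dimension $O(K^2L^2+NL)$. We may take $W$ invariant under conjugation. Let $H$ be the impedance map of the Galerkin method on $W$, compressed to $Y$. It is a contraction by \eqref{eq:contraction}, and it is realized by a system of order $2\dim W$. By \eqref{eq:coercive} the constant in C\'ea's lemma is moderate on $\Sigma$.
\qed\end{proof}

Let $\lambda=4/(\vartheta K)$. Define $\varphi(\omega)$ as the convolution of the indicator function of $|\omega|\le(1+\vartheta/2)K$ with the probability density proportional to $(\sin(\lambda\omega)/(\lambda\omega))^{2L}$. The function $\varphi$ is even and entire of exponential type $2L\lambda=\ell/2$, and $0\le\varphi\le1$ on $\R$. Hence
\begin{equation}\label{eq:type}
|\varphi(\omega)|^2\le e^{\ell|\Im\omega|} .
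\end{equation}
The density is at most $C\lambda L^{1/2}|\lambda\omega|^{-2L}$ for $|\Im\omega|\le1$, and $|\lambda\omega|\ge2$ for $|\omega|\ge\vartheta K/2$. It follows that $1-\varphi$ is negligible on $[-K,K]$, that $\varphi$ is negligible for real $|\omega|\ge(1+\vartheta)K$, and that $(1+|\omega|)^8\varphi(\omega)^2$ is moderate for $|\Im\omega|\le1$.

\subsection{Upper bound}

\begin{theorem}\label{thm:upper}
For every $\beta>0$ there are $C_\beta$ and $K_0$, depending only on $\Omega$ and $\beta$, with the following property. Let $K\ge K_0$ and $0<\varepsilon<1$, and let $Y\subset L_2(\Gamma)$ be any real subspace of dimension $N$. Assume that $\Lambda=K(N+1)/\varepsilon$ satisfies $\log\Lambda\le K^{1/2}$. Then there is a passive system on $Y$ of order
\[
n\le(m(\Omega)+\beta)K^3+C_\beta\bigl(K^2\log^6\Lambda+N\log^3\Lambda\bigr)
\]
that satisfies \eqref{eq:strict} and has error at most $\varepsilon/2$ in \eqref{eq:accuracy}. If $\Omega$ is convex, the term with $K^3$ can be omitted.
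\end{theorem}
\begin{proof}
Choose $\vartheta$ with $m_\vartheta\le m(\Omega)+\beta$. A tilde denotes evaluation at $s+\eta$.

(a) Define
\[
\Phi(s)=\varphi(-\mi s)^2\,\bigl(\widetilde S_Y(s)-\widetilde S^\ell_Y(s)\bigr).
\]
By \eqref{eq:type} and Lemma~\ref{lem:thin}, the growth of the first factor is compensated by the decay of the second. So $\Phi$ is bounded for $\Re s\ge0$, and it satisfies the assumptions of Lemma~\ref{lem:rational} with a moderate $M$.

On the imaginary axis $\varphi^2(\widetilde H-\widetilde S_Y^\ell)$ is negligible. For $|\omega|\le2K$ this follows from Lemma~\ref{lem:thin}, and elsewhere from the smallness of $\varphi$. Up to a negligible error on the whole axis, therefore,
\begin{equation}\label{eq:blend}
\Phi\approx\varphi^2(\widetilde S_Y-\widetilde H),\qquad\widetilde H+\Phi\approx\varphi^2\widetilde S_Y+(1-\varphi^2)\widetilde H .
\end{equation}
The last expression is a convex combination of contractions. It differs negligibly from $\widetilde S_Y$ for $|\omega|\le K$.

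(b) With $X=\widetilde S_Y-\widetilde H$ we have, up to a negligible error,
\[
[\Pi,\Phi]\approx[\Pi,\varphi]X\varphi+\varphi X[\Pi,\varphi]-\varphi[\Pi,\widetilde H]\varphi+\varphi[\Pi,\widetilde S_Y]\varphi .
\]
The convolution kernel of $\varphi$ is supported in $[-\ell/2,\ell/2]$. Hence $[\Pi,\varphi]=[\Pi,1_J\varphi1_J]$, where $1_J$ restricts to the time interval $J=[-\ell,\ell]$. For $t\in J$ and $|\omega|\le2K$ we have $|\omega t|=O(L)$, so $e^{\mi\omega t}$ may be replaced by its Taylor polynomial of degree $O(L)$. The first two terms thus have numerical rank $O(NL)$.

The rank of the third term is bounded by the order of $H$. The fourth is covered by \eqref{eq:loewner} and Lemma~\ref{lem:rank}. Altogether $[\Pi,\Phi]$ has numerical rank $m_\vartheta K^3+O(K^2L^6+NL^3)$.

(c) For large $C_*$, Lemma~\ref{lem:rational} gives a transfer function $\Phi_n$ of at most this order with $\|\Phi-\Phi_n\|_\infty=O(\Lambda^q\delta^{1/2})$. Put $F=\widetilde H+\Phi_n$. By \eqref{eq:blend} and the maximum principle,
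\[
\|F\|\le1+O(\Lambda^q\delta^{1/2})\ \text{ on }\Re s\ge0,\qquad\|F-\widetilde S_Y\|=O(\Lambda^q\delta^{1/2})\ \text{ on }[-\mi K,\mi K].
\]
Seen from any point of the half-disc in \eqref{eq:accuracy}, the segment $[-\mi K,\mi K]$ has harmonic measure at least $\frac12$ in the right half-plane. The two-constants theorem and Lemma~\ref{lem:lipschitz} give, on this half-disc,
\[
\|F-S_Y\|\le O(\Lambda^q\delta^{1/4})+CK^4\eta .
\]
Here $K^4\eta\le\varepsilon/K$, and $q$ does not depend on $C_*$. We fix $C_*\ge4(q+1)$ and then take $K_0$ large. This makes the last bound at most $\varepsilon/12$, and $\|F\|\le1+\varepsilon/12$.

The function $S_n=(1-\varepsilon/3)F$ now satisfies \eqref{eq:strict} and has error at most $\varepsilon/2$. The bounded real lemma provides a passive realization of the stated order.
\qed\end{proof}

\section{The optimal number of auxiliary variables}

It remains to pass from a finite-dimensional space $Y$ to all of $L_2(\Gamma)$.

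\begin{lemma}\label{lem:compress}
For fixed $\varepsilon\in(0,1)$ and large $K$ there is a real space $Y$ of dimension at most $C_\varepsilon K^2\log^4K$ such that, with respect to $L_2(\Gamma)=Y\oplus Y^\perp$,
\[
\bigl\|S(s)-\bigl(S_Y(s)\oplus(-I)\bigr)\bigr\|\le\varepsilon/2\qquad\text{for }\Re s>0,\ |s|\le K .
\]
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:near} with $N=0$ and a large $C_*$. Let $Y$ be spanned by the real and imaginary parts of the traces of $W_0$, together with the piecewise constants on a quasi-uniform partition of $\Gamma$ of width $c_1\varepsilon^2/K$. The trace and Poincar\'e inequalities give
\[
\|(I-P_Y)\gamma v\|\le C(c_1\varepsilon^2/K)^{1/2}\|\nabla v\| .
\]
Since $\|R(s)a\|_K\le CK^{-1/2}\|a\|$ and $I+S=2s\gamma U$, we obtain
\[
\|(I-P_Y)(I+S(s))\|\le\varepsilon/8\qquad\text{for }s\in\Sigma
\]
if $c_1$ is small. By Lemma~\ref{lem:lipschitz} the bound holds with $\varepsilon/4$ on the half-disc. By symmetry it also holds for $(I+S)(I-P_Y)$. The difference to be estimated is $(I+S)-P_Y(I+S)P_Y$, and the result follows.
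\qed\end{proof}

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded open Lipschitz set with connected exterior. Let $m(\Omega)=|\cR|/(12\pi^3)$, which vanishes if and only if $\Omega$ is convex.
\begin{enumerate}
\item For every $\varepsilon\in(0,1)$, with an absolute constant $C_0$,
\[
m(\Omega)-C_0\,\varepsilon\,|\Gamma|\diam\Omega\le\liminf_{K\to\infty}\frac{n(K,\varepsilon)}{K^3}\le\limsup_{K\to\infty}\frac{n(K,\varepsilon)}{K^3}\le m(\Omega).
\]
\item If $\Omega$ is convex and $0<\varepsilon\le\varepsilon_0(\Omega)$, then for large $K$
\[
cK^2\le n(K,\varepsilon)\le C_\varepsilon K^2\log^7K .
\]
\item If the spaces $Y=Y_K$ are resolving and have dimension $O(K^{5/2})$, and if $\varepsilon_K\to0$ with $\varepsilon_K\ge\exp(-K^{1/7})$, then
\[
n_Y(K,\varepsilon_K)=\bigl(m(\Omega)+o(1)\bigr)K^3 .
\]
\end{enumerate}
The upper bounds are attained by passive systems that satisfy \eqref{eq:strict}. In the first two cases the stability and error bounds of Lemma~\ref{lem:coupling} therefore hold for all times.
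\end{theorem}
\begin{proof}
The lower bounds follow from Theorem~\ref{thm:lower} and Lemma~\ref{lem:area}. For the upper bounds in the first two statements, apply Theorem~\ref{thm:upper} to the space of Lemma~\ref{lem:compress}. Extend the resulting system by $b=-(1-\varepsilon/4)a$ on $Y^\perp$. This adds no variables, preserves passivity and \eqref{eq:strict}, and gives a total error of at most $\varepsilon$.

In the third statement $\log\Lambda=O(K^{1/7})$, so that $K^2\log^6\Lambda+N\log^3\Lambda=o(K^3)$. In the first and third statements we let $K\to\infty$ and then $\beta\to0$.
\qed\end{proof}

\end{document}
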